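\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IC}{\mathbb C}
\newcommand{\IP}{\mathbb P}
\newcommand{\hh}{\widehat h}
\newcommand{\xh}{\widehat x}
\newcommand{\ov}{\overline}

\begin{document}

\title[Base and Threshold in Uniformity]{The Base and the Threshold in Uniform Mordell--Lang and Bogomolov Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a subvariety $X$ of a complex abelian variety meets a subgroup of rank $\rho$ in at most $c\cdot\kappa^\rho$ cosets, where the base $\kappa$ is explicit and depends only on $\dim(X)$. The degree of $X$ and the dimension of the ambient variety enter only through $c$. We also extend the uniform Bogomolov conjecture, and its combination with the Mordell--Lang conjecture, to every height threshold below the essential minimum. This range is optimal, and it is new already for curves in their Jacobians.
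\end{abstract}

\maketitle

Throughout, $A$ is an abelian variety of dimension $g$ over $\IC$ or $\Qb$, and $L$ is a symmetric ample line bundle on $A$. We let $X\subseteq A$ be an irreducible subvariety of dimension $d$ and degree $\delta=\deg_L(X)$. A \emph{coset} is a translate of an abelian subvariety. We say that $X$ \emph{generates} $A$ if it lies in no proper coset.

Consider first a curve of genus $g\geq2$ in its Jacobian. K\"uhne \cite[Theorem 3]{Ku} showed that the number of its points of N\'eron--Tate height at most some $c(g)>0$ is bounded in terms of $g$. Together with the work of Dimitrov, Gao, and Habegger \cite{DGH}, this bounds the number of its points in a subgroup of rank $\rho$ by $c'(g)^{1+\rho}$ \cite[Theorem 4]{Ku}. Yuan \cite{Yu21} gave a second proof. Gao, Ge, and K\"uhne \cite{GGK} extended both results to all subvarieties, with a bound $c(g,\delta)^{1+\rho}$ for the number of cosets. We are concerned with two constants in these statements: the base of the exponential and the height threshold.

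For curves in their Jacobians, Yu, Yuan, and Zhou \cite{YYZ} recently obtained the bound $10^{13}g^8(1+3\log(g)/g)^\rho$. In particular, the base stays bounded as the genus grows. In higher dimension, the known bases come from R\'emond's inequalities \cite{Re} and from the gap principle of \cite{GGK}, and both depend on the degree. Our first theorem removes this dependence.

\begin{theorem}[uniform Mordell--Lang with explicit base]\label{thm:base}
There is a constant $c_1=c_1(g,\delta)$ with the following property. Let $X\subseteq A$ be defined over $\IC$ and let $\Gamma\subseteq A(\IC)$ be a subgroup of finite rank $\rho$. Then $X\cap\Gamma$ is covered by at most
\[
c_1\cdot\kappa_d^{\,\rho},\qquad \kappa_d=6^d\sqrt{(d+1)!},
\]
cosets contained in $X$.
\end{theorem}

For example, all surfaces in all abelian varieties share the base $\kappa_2<89$.

For the second theorem, the ground field is $\Qb$. Let $V$ be the Hilbert space completion of $A(\Qb)\otimes\IR$ for the norm $|x|^2=\hh_L(x)$. For a subgroup $\Gamma\subseteq A(\Qb)$ of finite rank, we write $\Gamma_\IR$ for its span in $V$ and set
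\[
e(X,\Gamma)=\inf\{t\mid \{x\in X(\Qb)\mid\dist(x,\Gamma_\IR)^2\leq t\}\text{ is Zariski-dense in }X\}.
\]
For $\Gamma=0$, this is the essential minimum of $X$. No non-density statement can hold with a threshold above $e(X,\Gamma)$. We show that a uniform one holds with every threshold below it.

\begin{theorem}[uniform Bogomolov in the optimal range]\label{thm:range}
For each $0<\varepsilon<1$, there is a constant $c_2=c_2(g,\delta,\varepsilon)$ with the following property. Assume that $X$ generates $A$ and has finite stabilizer, and that $\Gamma\subseteq A(\Qb)$ has finite rank $\rho$. Then
\[
\{x\in X(\Qb)\mid\dist(x,\Gamma_\IR)^2\leq(1-\varepsilon)\,e(X,\Gamma)\}
\]
lies in a proper closed subset of $X$ of degree at most $c_2^{1+\rho}$.
\end{theorem}

In particular, let $C$ be a curve of genus $g\geq2$, let $D$ be a divisor of degree $1$, and let $e(C,D)$ be the essential minimum of $\hh([x]-D)$. Then
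\[
\#\{x\in C(\Qb)\mid \hh([x]-D)\leq(1-\varepsilon)\,e(C,D)\}\leq c(g,\varepsilon).
\]
The thresholds in \cite{GGK,Ku,Yu21} are unspecified small constants, or small multiples of heights attached to $X$. The same is true of Ge's uniform version \cite{Ge} of the theorem of Poonen \cite{Po} and Zhang \cite{Zh00}. The explicit threshold in \cite{YYZ} is a fixed multiple of the self-intersection of the admissible canonical bundle.

We should say what is not achieved here. The constants $c_1$ and $c_2$ are not made explicit, and we use the gap principle of \cite{GGK} as an input. We do not know whether the base in Theorem \ref{thm:base} can be made absolute. For curves in their Jacobians, the base in \cite{YYZ} is smaller than ours.

Let us outline the proof of Theorem \ref{thm:base}. The degree enters the usual arguments because $X$ can be nearly invariant under translations in some directions, which forces the covering of $\Gamma_\IR$ to be very fine. We measure this by an operator $0\leq S\leq1$, the average of the orthogonal projectors onto the tangent spaces of $X$. The height of $X-v$ has quadratic part $\langle(1-S)v,v\rangle$. The eigenvalues of $S$ depend on $X$, but its trace is always $d$. To use only the trace, we attach to each point a Gram operator in $\End(A)\otimes\IR$ and change the polarization so that the point spreads evenly over $d+1$ directions. A covering of absolute mesh then suffices. If the point occupies fewer directions, the finiteness of the stabilizer gives the same conclusion.

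For points of very different heights, we need a Vojta inequality that is governed by the same operator. It is proven by Faltings' method \cite{Fa}, with small sections supplied by the arithmetic Siu inequality as in \cite{Yu25}. The required bigness comes from the holomorphic Morse inequality and the law of large numbers; Demailly \cite{De11} combined these two tools in his work on jet differentials. Theorem \ref{thm:range} needs one further ingredient, namely Balla\"y's description of the essential minimum \cite{Ba}.

\medskip
\textbf{Notation and conventions.} \textit{Constants.} The degree of a closed subset is the sum of the $L$-degrees of its components. In Sections \ref{sec:heights}, \ref{sec:operator}, and \ref{sec:cells}, the ground field is $\Qb$, and we fix upper bounds for $g$, for $\deg_L(A)$, and for the degrees of the given subvarieties. \emph{Bounded} quantities and the constants implied by $\ll$ depend only on these bounds, unless we say otherwise. If $X$ generates $A$, then $\deg_L(A)$ is bounded in terms of $g$ and $\delta$, because $A$ is the sum of $g$ copies of $X-X$.

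\textit{Endomorphisms.} We endow $E=\End(A)\otimes\IR$ with the Rosati involution of $L$. Fix an embedding $\Qb\subset\IC$, and let $T$ be the Lie algebra of $A(\IC)$ with the hermitian form of $L$. The algebra $E$ acts on $V$ and on $T$, and in both cases the involution is the adjoint. Traces, ranks, and norms are those on $T$. Positive elements and projectors in $E$ are understood to be symmetric, and \emph{rational} means lying in $\End(A)\otimes\IQ$. For $x\in V$, the \emph{Gram operator} $G(x)\in E$ is the symmetric element such that
\[
\tr(\beta\,G(x))=\langle\beta x,x\rangle\quad\text{for all symmetric }\beta\in E.
\]
It is positive semidefinite and has trace $|x|^2$.

\section{Heights}\label{sec:heights}

\subsection{Canonical bundles}
Heights and arithmetic intersection numbers are normalized to be independent of the number field, and $n_\nu$ denotes the resulting weight of a place $\nu$. For a non-zero section $s$ of an adelic line bundle, we set $h(s)=\sum_\nu n_\nu\log\sup\|s\|_\nu$.

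A rational symmetric $\beta\in E$ defines a symmetric $\IQ$-line bundle $\ov L_\beta$ with its canonical metrics. Its height function is $\langle\beta x,x\rangle$, its curvature is the hermitian form given by $\beta$, and it is nef if $\beta\geq0$. We use the same notation on powers of $A$, and extend it to real $\beta$ by linearity.

Let $\beta>0$ and let $Z\subseteq A$ be irreducible of dimension $n$. We write $e_\beta(Z)$ for the essential minimum of $\langle\beta x,x\rangle$ on $Z$, and put
\[
\hh_\beta(Z)=\frac{\ov L_\beta^{\,n+1}\cdot Z}{(n+1)\,L_\beta^n\cdot Z}.
\]
The index is dropped if $\beta=1$. Zhang's inequalities \cite[Theorem 1.10]{Zh95} give
\begin{equation}\label{eq:zhang}
0\leq\hh_\beta(Z)\leq e_\beta(Z)\leq(n+1)\,\hh_\beta(Z).
\end{equation}
Both $e_\beta(Z-v)$ and $\hh_\beta(Z-v)$ extend continuously to $v\in V$; for the second, see Lemma \ref{lem:translate}. With the stable Faltings height $h_{\mathrm{Fal}}$, we set
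\[
h(A)=\max\{1,h_{\mathrm{Fal}}(A)\},\qquad h(Z)=h(A)+\hh(Z).
\]

\subsection{Results from the literature}
We use the following facts.

\smallskip
(A) The bundle $4L$ embeds $A$ in a projective space of bounded dimension. In suitable coordinates, the Weil height $h_W$ satisfies $h(A)+h_W(x)\asymp h(A)+|x|^2$. This follows from the Silverman--Tate estimate \cite[Theorem A.1]{DGH} on the relevant moduli spaces and the comparison of moduli heights with the Faltings height. By Zhang's inequalities, $h(A)+h_W(Z)\asymp h(Z)$ for subvarieties as well.

\smallskip
(B) Let $X^\circ$ be the complement of the union of all positive-dimensional cosets in $X$. If $X$ has finite stabilizer, then $X\setminus X^\circ$ is a proper closed subset \cite{Ka}. Its degree is bounded. Indeed, it is the image of the set of pairs $(x,w)\in X\times\IP(T)$ such that all iterated derivatives along $w$ of the equations of $X$ vanish at $x$, and this is a closed condition in families. If in addition $X$ generates $A$, then $e(X)\gg h(A)$ by \cite[Theorem 1.2]{GGK}.

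\smallskip
(C) Let $\beta>0$ be rational and $\varepsilon>0$. On the normalization of $Z$, some multiple $kL_\beta$ has a section $s\neq0$ with $h(s)/k\leq-e_\beta(Z)+\varepsilon$ \cite{Ba}.

\smallskip
(D) Let $\ov M_1,\ov M_2$ be nef adelic $\IQ$-line bundles on a normal projective variety of dimension $D$, and assume that $N=M_1-M_2$ is big. For every $\varepsilon>0$, some multiple $kN$ has a section $s\neq0$ with
\[
h(s)/k\leq \ov M_1^{\,D}\cdot\ov M_2/\vol(N)+\varepsilon.
\]
This combines the arithmetic Siu inequality \cite[Theorem 2.2]{Yu08} with Minkowski's theorem; see \cite{Yu25}.

\smallskip
(E) Let $F\neq0$ be a multihomogeneous polynomial of multidegree $(\delta_1,\dots,\delta_m)$ on $\prod_i\IP^{n_i}$. Its \emph{index} at a point is the minimum of $\sum_i|I_i|/\delta_i$ over the multi-indices $(I_1,\dots,I_m)$ of its non-zero Taylor coefficients. Given $\sigma>0$, there is a constant $c=c(\sigma,n_1,\dots,n_m)$ with the following property. If $\delta_i\geq c\,\delta_{i+1}$ for all $i$, then each point of index at least $\sigma$ lies on a proper product subvariety $\prod_iY_i$ with
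\[
\deg(Y_i)\leq c,\qquad\sum_i\delta_i\,h_W(Y_i)\leq c\,\Bigl(h_W(F)+\sum_i\delta_i\Bigr).
\]
This is Faltings' product theorem \cite[Section 3]{Fa}, \cite{Ev}. If $m=1$, all points of index at least $\sigma$ lie on one hypersurface of degree at most $n_1/\sigma$, by the Waldschmidt--Skoda inequality (see \cite{EV}).

\subsection{Small sections and heights of points}
The next lemma is the Diophantine step of Faltings' method, stated for canonical metrics. It is important that the coefficient $\varepsilon$ in its error term can be chosen freely.

\begin{lemma}\label{lem:faltings}
Given $m\geq1$ and $\varepsilon>0$, there is a constant $c$, depending on $m$, $\varepsilon$, and the fixed bounds, such that the following holds. Let $Z_1,\dots,Z_m\subseteq A$ be irreducible of positive dimension, and let $w_1,\dots,w_m>0$ satisfy $w_i\geq c\,w_{i+1}$. Let $B$ be a rational symmetric endomorphism of $A^m$ with
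\[
-\diag(w_i)\leq B\leq\diag(w_i).
\]
Let $s\neq0$ be a section of $kL_B$ on the normalization of $Y=\prod_iZ_i$, and put $\lambda=h(s)/k$. Then each $x\in Y(\Qb)$ satisfies one of the following:
\begin{enumerate}
\item[(i)] $\langle Bx,x\rangle\geq-\lambda-\varepsilon\sum_iw_i\,(h(Z_i)+|x_i|^2)$;
\item[(ii)] some $x_i$ lies on an irreducible $Z'\subsetneq Z_i$ with $\deg(Z')\leq c$ and
\[
w_i\,h(Z')\leq c\,\Bigl(\max\{\lambda,0\}+\sum_jw_j\,h(Z_j)\Bigr).
\]
\end{enumerate}
If $m=1$, the points violating \textup{(i)} lie in one proper closed subset of degree at most $c$.
\end{lemma}

\begin{proof}
Replacing $s$ by a power, we may assume $kw_m\geq1$. Put $n_i=\dim(Z_i)$.

\emph{Projections.} We use the embedding from (A) and proceed as in \cite[Section 2]{Fa}. Choose linear forms $\ell_0,\dots,\ell_{n_i},\ell$ with bounded integer coefficients such that $\pi_i=(\ell_0:\dots:\ell_{n_i})$ is a finite morphism on $Z_i$, and such that adjoining $\ell$ maps $Z_i$ birationally onto a hypersurface. The equation of this hypersurface is monic in $\ell$, of bounded degree, and of height $\ll h(Z_i)$. Let $\Delta_i$ be the product of its discriminant with $\ell_0$. If $\Delta_i(\pi_i(x_i))=0$ for some $i$, then (ii) holds by the arithmetic B\'ezout theorem. We assume from now on that this is not the case.

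Let $t_i$ be the affine coordinates $\ell_j/\ell_0$, translated so that they vanish at $x_i$. By Eisenstein's theorem, that is, by the quantitative implicit function theorem and the product formula, there are radii $r_{i,\nu}\leq1$, almost all equal to $1$, with
\begin{equation}\label{eq:radii}
\sum_\nu n_\nu\log(1/r_{i,\nu})\ll h(Z_i)+|x_i|^2,
\end{equation}
such that $\pi_i$ has an analytic inverse through $x_i$ on the polydisc $|t_i|_\nu<r_{i,\nu}$.

\emph{The metrics on the polydiscs.} Let $\nu$ be non-archimedean. An analytic map from a closed polydisc to an abelian variety lifts to the Raynaud extension. The lift has constant tropicalization, because units on a polydisc have constant absolute value. Its image in the quotient with good reduction lies in one residue class, because an affine space has no non-constant map to an abelian variety. On the Raynaud extension, a canonical metric is a model metric from that quotient, multiplied by a function of the tropicalization \cite{Gu}. Hence $k\ov L_B$ has a frame of constant norm on every closed polydisc inside the product of our polydiscs.

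Let $\nu$ be archimedean, and lift the inverse of $\pi_i$ to a map $z_i$ into the Lie algebra. The intersection of the polydisc with a complex line through the origin is mapped injectively into a curve of bounded degree, so its image has bounded area. Hence $|z_i(t_i)-z_i(0)|\ll\varrho$ for $|t_i|\leq\varrho\, r_{i,\nu}$ and $\varrho\leq1/2$. The curvature of $\ov L_B$ is the constant form $B$. On these smaller polydiscs, $k\ov L_B$ therefore has a frame whose logarithmic norm varies by $O(k\varrho^2\sum_iw_i)$.

\emph{Small index.} Let $\pi=\prod_i\pi_i$, and let $F$ be an equation of $\pi_*\mathrm{div}(s)$. Its degree in the $i$-th group of variables is $\ll kw_i$. Multiplying by powers of the forms $\ell_0$, we may assume that this degree is $\delta_i=\lceil Ckw_i\rceil$ for a bounded $C$. The index of $s$ at $x$, taken with the coordinates $t_i$ and the weights $\delta_i$, is at most the index of $F$ at $\pi(x)$.

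Suppose that the latter is less than $\sigma$. A non-zero Taylor coefficient of $s$ of minimal weighted order does not depend on the frame. It is thus a non-zero algebraic element of the fibre of $kL_B$ at $x$. We bound its norms by Cauchy's inequalities and sum over all places. With \eqref{eq:radii}, this gives
\[
\langle Bx,x\rangle\geq-\lambda-O\bigl(\sigma\log(1/\varrho)+\varrho^2\bigr)\sum_iw_i\,(h(Z_i)+|x_i|^2).
\]
Choosing first $\varrho$ and then $\sigma$ small in terms of $\varepsilon$, we obtain (i).

\emph{Large index.} Suppose that $F$ has index at least $\sigma$ at $\pi(x)$. If $m=1$, the last assertion of (E) proves the last assertion of the lemma. For (ii), we have to bound $h_W(F)$.

Let $\ov O_i$ be the pullback by $\pi_i$ of $\mathcal O(1)$ with its canonical toric metric. Up to $O(\sum_i\delta_i)$, the height of $F$ is its Mahler measure, which equals
\[
\mathrm{div}(s)\cdot\prod_i\ov O_i^{\,n_i}\leq k\,\ov L_B\cdot\prod_i\ov O_i^{\,n_i}+\deg(\pi)\,h(s).
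\]
As $\ov L_{\diag(w_i)}-\ov L_B$ is nef, the first term on the right is $\ll k\sum_iw_i\,\ov L\cdot\ov O_i^{\,n_i}\cdot Z_i$. By (A) and Zhang's inequalities,
\[
\ov L\cdot\ov O_i^{\,n_i}\cdot Z_i\leq(\ov L+\ov O_i)^{n_i+1}\cdot Z_i\ll h(Z_i).
\]
Thus $h_W(F)\ll k(\max\{\lambda,0\}+\sum_iw_ih(Z_i))$. We now apply (E) and choose $i$ with $Y_i\neq\IP^{n_i}$. A component $Z'$ of $\pi_i^{-1}(Y_i)$ through $x_i$ has bounded degree and satisfies $h(Z')\ll h(Z_i)+h_W(Y_i)$. This gives (ii).
\end{proof}

\begin{lemma}\label{lem:ball}
Let $Z\subseteq A$ be irreducible of positive dimension, let $b\in E$ be positive definite, and put $\beta=b^2$. Let $v\in V$, $H\geq h(Z)+|v|^2$, and $\varepsilon>0$. The points $z\in Z(\Qb)$ with
\[
|z|^2\leq H,\qquad |b(z-v)|^2\leq e_\beta(Z-v)-\varepsilon H
\]
lie in a proper closed subset whose degree is bounded in terms of $\varepsilon$, $\|b\|$, and the fixed bounds.
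\end{lemma}

\begin{proof}
After a small perturbation and a halving of $\varepsilon$, we may assume that $b$ is rational and $v\in A(\Qb)$. We have $h(Z-v)\ll H$ by \eqref{eq:zhang}. By (C), there is a section on the normalization of $Z-v$ with $\lambda\leq-e_\beta(Z-v)+\varepsilon H/2$. Apply Lemma \ref{lem:faltings} with $m=1$, $B=\beta$, $w_1=\|\beta\|$, and a sufficiently small error coefficient. All points in question violate (i).
\end{proof}

\section{The tangent operator}\label{sec:operator}

Let $Z\subseteq A$ be irreducible of dimension $n\geq1$, let $b\in E$ be positive definite, and put $\beta=b^2$. For a smooth point $z\in Z(\IC)$, we regard the tangent space $T_z$ as a subspace of $T$ and let $P_z$ be the orthogonal projector onto $bT_z$. Let $\mu$ be the probability measure on $Z(\IC)$ that is proportional to $c_1(\ov L_\beta)^n$. We define
\[
S=S(Z,b)=\int P_z\,d\mu(z),\qquad\text{so that}\qquad0\leq S\leq1,\quad\tr(S)=n.
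\]
Write $\omega_\gamma$ for the invariant $(1,1)$-form attached to a hermitian operator $\gamma$ on $T$. Computing at each point, we find
\begin{equation}\label{eq:share}
\tr(\gamma S)=\frac{n}{L_\beta^n\cdot Z}\int_Z\omega_{b\gamma b}\wedge\omega_\beta^{n-1}.
\end{equation}

\begin{lemma}\label{lem:translate}
The operator $S$ lies in $E$, and it is rational if $b$ is. The function $v\mapsto\hh_\beta(Z-v)$ is a continuous quadratic polynomial on $V$ with quadratic part
\[
Q_{Z,b}(v)=\langle(1-S)bv,bv\rangle.
\]
Moreover, the following hold.
\begin{enumerate}
\item[(a)] $\hh_\beta(Z-v)^{1/2}\geq Q_{Z,b}(v)^{1/2}-\hh_\beta(Z)^{1/2}$.
\item[(b)] There is an $E$-submodule $U_Z\subseteq V$ of bounded dimension, independent of $b$, such that $\hh_\beta(Z-v)\geq Q_{Z,b}(v'')$, where $v''$ is the component of $v$ orthogonal to $U_Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a curve $C\subseteq A$, define a hermitian operator $\Sigma_C$ by $\tr(\gamma\Sigma_C)=\int_C\omega_\gamma$. Up to sign, this is Matsusaka's endomorphism, obtained by composing $\phi_L$, pullback to the Jacobian of the normalization of $C$, and pushforward to $A$ \cite[Section 5.4]{BL}. Hence it is a rational element of $E$. We extend $\Sigma$ linearly to $1$-cycles; it depends only on the homology class. By \eqref{eq:share},
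\[
S=\frac{n}{L_\beta^n\cdot Z}\;b\,\Sigma\,b,\qquad\Sigma=\Sigma_{L_\beta^{n-1}\cdot Z},
\]
which proves the first assertion.

For $w\in A(\Qb)\otimes\IR$, let $\ov N_w$ be the numerically trivial, canonically metrized $\IR$-line bundle with height function $\langle w,x\rangle$. Its curvature vanishes at all places. The theorem of Faltings and Hriljac gives $\ov N_w^{\,2}\cdot C=-\frac12\langle\Sigma_Cw,w\rangle$. Cutting $Z$ down to a $1$-cycle, we infer that $\ov N_w^{\,2}\cdot\ov L_\beta^{\,n-1}\cdot Z=-\frac12\langle\Sigma w,w\rangle$, and that intersection numbers with three or more factors $\ov N_w$ vanish.

The translate of $\ov L_\beta$ with height function $|b(x-v)|^2$ is $\ov L_\beta-2\ov N_{\beta v}+|bv|^2$. Expanding its top self-intersection yields
\[
\hh_\beta(Z-v)=\hh_\beta(Z)-2\,\frac{\ov L_\beta^{\,n}\cdot\ov N_{\beta v}\cdot Z}{L_\beta^n\cdot Z}+Q_{Z,b}(v).
\]
This polynomial is non-negative. Its linear part is therefore at most $2(\hh_\beta(Z)Q_{Z,b}(v))^{1/2}$ in absolute value, which gives continuity and (a).

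In particular, $\ov L_\beta^{\,n}\cdot\ov N_w\cdot Z=\langle\xi_\beta,w\rangle$ for some $\xi_\beta\in V$. The map $\beta\mapsto\xi_\beta$ is a polynomial of degree $n$ in boundedly many variables. Let $U_Z$ be the $E$-module generated by its coefficients. Both $U_Z$ and $U_Z^\perp$ are stable under $E$. For $v=v'+v''$ with $v'\in U_Z$, we thus have $\hh_\beta(Z-v)=\hh_\beta(Z-v')+Q_{Z,b}(v'')$, and (b) follows.
\end{proof}

The next lemma is the only place where we quantify the finiteness of the stabilizer. Its constants depend on the degree, but the number $k-1$ in (b) does not.

\begin{lemma}\label{lem:stab}
Assume that $Z$ has finite stabilizer.
\begin{enumerate}
\item[(a)] We have $\langle(1-S(Z,1))w,w\rangle\gg1$ for all unit vectors $w\in T$. Hence $Q_{Z,1}(v)\gg|v|^2$.
\item[(b)] Let $W\in E$ be a projector of rank $k\geq1$, and let $b_0\in E$ satisfy $C^{-1}W\leq b_0\leq CW$. For $t\geq1$ and $b=b_0+t(1-W)$, we have
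\[
\tr(W\,S(Z,b))\leq k-1+O_C(t^{-2}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The intersection of all $T_z$ is the Lie algebra of the stabilizer, so it is zero. Hence $n+1$ general tangent spaces intersect trivially, and the map
\[
Z^{n+1}\longrightarrow A^n,\qquad(z_0,\dots,z_n)\longmapsto(z_1-z_0,\dots,z_n-z_0),
\]
is generically finite. The pullback of the product polarization thus has top self-intersection at least $1$.

We compare the form of this pullback with the product form on $Z^{n+1}$. All its eigenvalues are bounded. Testing it on $(P_{z_0}w,\dots,P_{z_n}w)$ shows that the smallest one is $\ll\sum_i\dist(w,T_{z_i})^2$. Integrating the determinant, we obtain
\begin{equation}\label{eq:dist}
1\ll\int\dist(w,T_z)^2\,d\mu(z)=\langle(1-S(Z,1))w,w\rangle.
\end{equation}

(b) If $k>n$, it suffices to note that $\tr(WS)\leq n$. Assume $k\leq n$. Put $\tau=t^2$ and
\[
\phi(\tau)=(L_{b_0^2}+\tau L_{1-W})^n\cdot Z.
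\]
The coefficients of this polynomial are non-negative and $O_C(1)$. By \eqref{eq:share}, we have $\tr((1-W)S)=\tau\phi'(\tau)/\phi(\tau)$.

Fix a unit vector $w\in WT$, and let $p_1,\dots,p_n\in[0,1]$ be the eigenvalues of the form $W$ restricted to $T_z$. Their complements $1-p_i$ consist of $n-k$ ones and the squared sines of the $k$ principal angles between $WT$ and $T_z$. The largest of these squared sines is at least $\dist(w,T_z)^2$. Hence
\[
\prod_i\bigl(p_i+\tau(1-p_i)\bigr)\geq\tau^{n-k+1}\dist(w,T_z)^2,
\]
and \eqref{eq:dist} gives $\phi(\tau)\gg_C\tau^{n-k+1}$. The terms of degree at most $n-k$ thus make up a proportion $O_C(1/\tau)$ of $\phi(\tau)$. It follows that $\tau\phi'/\phi\geq n-k+1-O_C(1/\tau)$. As $\tr(S)=n$, this is the assertion.
\end{proof}

We call $X$ \emph{centered} if $\hh(X)\leq1+\inf_v\hh(X-v)$. Every $X$ has a centered translate by a point of $A(\Qb)$.

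\begin{lemma}\label{lem:gap}
If $X$ is centered, generates $A$, and has finite stabilizer, then
\[
e(X-v)\geq\hh(X-v)\gg h(X)+|v|^2\qquad\text{for all }v\in V.
\]
\end{lemma}

\begin{proof}
By (B) and \eqref{eq:zhang}, we have $\hh(X-v)\gg h(A)$. As $X$ is centered, this gives $\hh(X-v)\gg h(X)$. Lemmas \ref{lem:translate} (a) and \ref{lem:stab} (a) give $|v|^2\ll\hh(X-v)+\hh(X)$.
\end{proof}

\section{Proof of Theorems \ref{thm:base} and \ref{thm:range}}

Both theorems rest on the following proposition, which is proven in the next section.

\begin{proposition}\label{prop:main}
There are constants $\eta,c_3>0$, depending only on $g$ and $\delta$, with the following property. Let $X\subseteq A$ be defined over $\Qb$, of dimension $d\geq1$, centered, generating, and with finite stabilizer. For every linear subspace $\Lambda\subseteq V$ of dimension $\rho$, the set
\[
\{x\in X(\Qb)\mid\dist(x,\Lambda)^2\leq\eta^2\,(h(X)+|x|^2)\}
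\]
is covered by at most $c_3\,(6\sqrt{d+1})^\rho$ proper closed subsets of $X$ of degree at most $c_3$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:base} using Proposition \ref{prop:main}]
In this proof, bounded means bounded in terms of $g$ and $\delta$. We first establish the following claim. \emph{If $X$ has positive dimension, generates $A$, and has finite stabilizer, then $X\cap\Gamma$ is covered by $N\ll(6\sqrt{d+1})^\rho$ divisors in $|nL|$ that do not contain $X$, where $n$ is bounded.}

Over $\Qb$, choose $a$ such that $X-a$ is centered, and apply the proposition to the span of $\Gamma$ and $a$. Each of the resulting closed subsets lies in a divisor of the required kind.

Suppose that the claim fails over $\IC$ with the same $N$ and $n$. The $N$-tuples of such divisors, restricted to $X$, are parameterized by a projective variety, and covering a given point is a closed condition. Hence some finite subset $F\subseteq X\cap\Gamma$ already admits no such covering. Spread out $(A,L,X,F)$ over a $\Qb$-variety. The hypotheses on $X$ and the non-existence of a covering are constructible conditions, so they hold at a general $\Qb$-point. The specialization of $F$ generates a group of rank at most $\rho$. This contradicts the claim over $\Qb$.

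We now prove the theorem by induction on $d$, the case $d=0$ being trivial. We may assume that $X\cap\Gamma$ is non-empty and translate by one of its points. Replacing $A$ by an abelian subvariety, we may then assume that $X$ generates $A$.

If the stabilizer of $X$ is finite, the claim covers $X\cap\Gamma$ by $O((6\sqrt{d+1})^\rho)$ subvarieties of dimension $d-1$ and bounded degree. We conclude by induction, since $\kappa_d=6\sqrt{d+1}\,\kappa_{d-1}$.

Otherwise, let $A_1\neq0$ be the identity component of the stabilizer. It is a component of an intersection of translates of $X$, so its degree is bounded. The same then holds for its complementary abelian subvariety $A_2$. The closed set $X'=X\cap A_2$ has bounded degree and dimension less than $d$, and the group $\Gamma'=A_2\cap(\Gamma+A_1)$ has rank at most $\rho$. We have $X=A_1+X'$ and $X\cap\Gamma\subseteq A_1+(X'\cap\Gamma')$. The induction hypothesis for the components of $X'$ finishes the proof.
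\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:range} using Proposition \ref{prop:main}]
Translate $X$ so that it is centered. This replaces $\Gamma_\IR$ by an affine subspace $\Lambda_0\subseteq V$ of dimension $\rho$. Write $e$ for the original number $e(X,\Gamma)$. Let $v_0$ be the point of $\Lambda_0$ nearest to the origin, and put $H=h(X)+|v_0|^2$. For all $v\in\Lambda_0$, we have
\begin{equation}\label{eq:eH}
e\leq e(X-v),\qquad e(X-v)\gg H,
\end{equation}
the first by definition and the second by Lemma \ref{lem:gap}. Moreover, $e\leq e(X-v_0)\ll H$ by \eqref{eq:zhang}.

Consider the points $x$ with $\dist(x,\Lambda_0)^2\leq(1-\varepsilon)e$. Those with $|x|^2\geq e/\eta^2$ are covered by Proposition \ref{prop:main}, applied to the linear span of $\Lambda_0$.

The remaining points satisfy $|x|^2\ll H$, and so do their orthogonal projections to $\Lambda_0$. For $0<\varepsilon'<1$, these projections are covered by $O(1/\varepsilon')^\rho$ balls of radius $\varepsilon'\sqrt H$ with centers $v\in\Lambda_0$ satisfying $|v|^2\ll H$. If the projection of $x$ lies in the ball around $v$, then \eqref{eq:eH} gives
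\[
|x-v|^2\leq(1-\varepsilon)\,e(X-v)+\varepsilon'^2H\leq e(X-v)-\varepsilon'^2H,
\]
provided that $\varepsilon'$ is small in terms of $\varepsilon$, $g$, and $\delta$. By Lemma \ref{lem:ball}, the points belonging to each ball lie in a proper closed subset whose degree is bounded in terms of $\varepsilon$, $g$, and $\delta$.
\end{proof}

\section{Proof of Proposition \ref{prop:main}}\label{sec:cells}

Let $X$ be as in the proposition and let $0<\eta<1$, to be fixed at the end. By (B), it suffices to treat the points of $X^\circ$. For such a point, we set
\[
r(x)=(h(X)+|x|^2)^{1/2},\qquad\xh=x/r(x)\in V.
\]
We call $x$ \emph{large} if $|x|^2\geq h(X)/\eta$. We put $U=0$ when dealing with large points, and $U=U_X$ (Lemma \ref{lem:translate} (b)) when dealing with the others. The components of a vector $v$ in $U$ and $U^\perp$ are denoted by $v'$ and $v''$.

\subsection{Cells}
Let $G\in E$ be positive semidefinite with $\tr(G)\leq1$. Let $\vartheta$ be the smallest number $\geq\eta$ such that
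\[
\tr\bigl(G(G+\vartheta)^{-1}\bigr)\leq d+1,
\]
and put $b_G=(G+\vartheta)^{-1/2}$. Note that $\vartheta\leq1$, and that equality holds in the display if $\vartheta>\eta$.

An \emph{$\eta$-cell} is a non-empty subset of $X^\circ(\Qb)$, consisting either of large points only or of non-large points only, for which there are such a $G$ and a vector $v\in V$ with
\begin{equation}\label{eq:cell}
\|G(\xh'')-G\|\leq\eta^2,\qquad|\xh'-v'|\leq\eta,\qquad|b_G(\xh''-v'')|\leq2/5
\end{equation}
for all its points $x$.

\begin{lemma}\label{lem:count}
If $\eta$ is small in terms of $g$, the points $x\in X^\circ(\Qb)$ with $\dist(\xh,\Lambda)\leq\eta$ are covered by $O_\eta((6\sqrt{d+1})^\rho)$ $\eta$-cells.
\end{lemma}

\begin{proof}
We have $|\xh|\leq1$, and the spaces $E$ and $U$ have bounded dimension. Hence $O_\eta(1)$ pairs $(G,v')$ suffice for the first two conditions in \eqref{eq:cell}. Fix such a pair. Since $\|b_G\|^2\leq1/\eta$, the corresponding points satisfy
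\[
|b_G\xh''|^2=\tr\bigl((G+\vartheta)^{-1}G(\xh'')\bigr)\leq d+1+g\eta.
\]
Moreover, $b_G\xh''$ is within distance $\sqrt\eta$ of the space $b_G\Lambda''$, whose dimension is at most $\rho$. In this space, the ball of radius $\sqrt{d+1+g\eta}$ is covered by at most
\[
\Bigl(1+\frac{2\sqrt{d+1+g\eta}}{2/5-\sqrt\eta}\Bigr)^\rho\leq(6\sqrt{d+1})^\rho
\]
balls of radius $2/5-\sqrt\eta$. Their centers provide the vectors $b_Gv''$.
\end{proof}

The remaining lemmas are proven by considering sequences of data $(A,L,X)$ and of $\eta$-cells with $\eta\to0$. We omit the sequence index and pass to subsequences freely. Within such an argument, ``bounded'', $\ll$, and $o(1)$ refer to the sequence, and they are uniform over the points of the cell.

\begin{lemma}\label{lem:separate}
Consider a sequence of $\eta$-cells with $\eta\to0$ and $\|G\|\gg1$. Let $Z_1,\dots,Z_m\subseteq A$ be sequences of irreducible subvarieties of bounded degree, with finite stabilizer and with $1\leq\dim(Z_i)\leq d$. Along a subsequence, there are $v\in V$ and a rational positive definite $b\in E$, with $\|b\|$ and $\|b^{-1}\|$ bounded, such that
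\[
|b(\xh-v)|^2\leq1/6,\qquad Q_{Z_i,b}(v'')\geq1/3,\qquad|bv''|^2\leq5d
\]
for all points $x$ of the cell and all $i$.
\end{lemma}

\begin{proof}
We construct $b$ and $v$ such that, for all $x$ and $i$,
\begin{equation}\label{eq:three}
|b(\xh''-v'')|\leq\tfrac25+o(1),\quad Q_{Z_i,b}(\xh'')\geq0.99,\quad|b\xh''|^2\leq d+1+o(1).
\end{equation}
This suffices. Indeed, we keep $v'$ from \eqref{eq:cell}, so that $|b(\xh'-v')|=o(1)$. As $Q_{Z_i,b}^{1/2}$ is a seminorm bounded by $|b\,\cdot\,|$, the asserted inequalities follow from the triangle inequality. They hold with room to spare, so that $b$ can be replaced by a nearby rational element.

Write $S_i=S(Z_i,b)$. If $b$ is bounded, the definition of the Gram operator and \eqref{eq:cell} give
\begin{equation}\label{eq:Qtrace}
Q_{Z_i,b}(\xh'')=\tr\bigl((1-S_i)\,bGb\bigr)+o(1),\qquad|b\xh''|^2=\tr(bGb)+o(1).
\end{equation}

Assume first that $\vartheta\gg1$. We take $b=b_G$ and the vector $v$ from \eqref{eq:cell}. Eventually $\vartheta>\eta$, so that $bGb=G(G+\vartheta)^{-1}\leq1$ has trace $d+1$. Hence
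\[
\tr\bigl((1-S_i)\,bGb\bigr)\geq d+1-\tr(S_i)\geq1,
\]
and \eqref{eq:three} follows.

Assume now that $\vartheta\to0$. We may suppose that the eigenvalues of $G$ converge. Let $W\in E$ be the spectral projector for those with non-zero limit, and let $k$ be its rank. Then $k\geq1$ by hypothesis, and $k\leq d+1$ by the definition of $\vartheta$. Let $b_0$ be $G^{-1/2}$ on the image of $W$ and zero on its kernel. We take $b=b_0+t(1-W)$ for a large constant $t$, and we replace $v''$ by $Wv''$.

On the image of $W$, the operators $b$ and $b_G$ differ by a factor $1+o(1)$. On its kernel, we have $|(1-W)\xh''|^2=\tr((1-W)G(\xh''))=o(1)$. This gives the first inequality in \eqref{eq:three}. Since $bGb=W+o(1)$, the third follows from \eqref{eq:Qtrace}. Finally, Lemma \ref{lem:stab} (b) yields
\[
Q_{Z_i,b}(\xh'')=k-\tr(WS_i)+o(1)\geq1-O(t^{-2})+o(1),
\]
which is at least $0.99$ if $t$ is large enough.
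\end{proof}

For cells of large points, we have $\tr(G)=1+o(1)$. The hypothesis $\|G\|\gg1$ is then automatic.

\subsection{Points of the same size}

\begin{lemma}\label{lem:onescale}
Let $\eta$ be small in terms of $g$ and $\delta$. An $\eta$-cell on which $r_0\leq r(x)\leq(1+\eta)r_0$ for some $r_0$ lies in a proper closed subset of $X$ of degree at most $1/\eta$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $\eta\to0$. It suffices to show that, along a subsequence, the cells lie in proper closed subsets of bounded degree.

If $G\to0$, then $\xh''=o(1)$. For a point $y$ of the cell, all other points then satisfy $|x-y|^2=o(r_0^2)$. On the other hand, $e(X-y)\gg r_0^2$ by Lemma \ref{lem:gap}. Lemma \ref{lem:ball} applies with $b=1$.

Otherwise, we take $b$ and $v$ from Lemma \ref{lem:separate} with $Z_1=X$, and put $\beta=b^2$. Then $|v|\ll1$, and all points of the cell satisfy
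\[
|b(x-r_0v)|^2\leq(1/6+o(1))\,r_0^2.
\]
We claim that
\[
e_\beta(X-r_0v)\geq\hh_\beta(X-r_0v)\geq(1/3-o(1))\,r_0^2.
\]
For non-large points, this is Lemma \ref{lem:translate} (b). For large points, it follows from Lemma \ref{lem:translate} (a), because $v=v''$ and $\hh_\beta(X)\ll h(X)=o(r_0^2)$. Again, Lemma \ref{lem:ball} applies.
\end{proof}

\subsection{Points of different sizes}
It remains to prove our version of Vojta's inequality. We set $\theta=1/(100d)$ and fix an integer $m$, depending only on $g$ and $d$, such that
\begin{equation}\label{eq:m}
\frac{16d}{m\theta^4}\leq\frac14\Bigl(\frac{\theta^2}{4}\Bigr)^g.
\end{equation}

\begin{lemma}\label{lem:vojta}
Let $\eta$ be small in terms of $g$ and $\delta$. No $\eta$-cell of large points contains points $x_1,\dots,x_m$ with $r(x_{i+1})\geq r(x_i)/\eta$ for all $i<m$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $\eta\to0$. Consider all subsequences and all choices of irreducible subvarieties $Z_i\subseteq X$ of bounded degree such that
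\[
x_i\in Z_i,\qquad h(Z_i)=o(r(x_i)^2).
\]
The choice $Z_i=X$ is admissible, since the points are large. We fix a choice that minimizes $D=\sum_i\dim(Z_i)$. No $Z_i$ is a point, because $|x_i|^2\sim r(x_i)^2$. Each $Z_i$ has finite stabilizer, because $x_i\in X^\circ$.

Take $b$ and $v$ from Lemma \ref{lem:separate}, and recall that $v=v''$. Put
\[
\beta=b^2,\qquad\ov S=\frac1m\sum_iS(Z_i,b),\qquad\gamma=(\ov S+\theta)^{-1}.
\]
These are rational elements of $E$. Choose rational numbers $a_i\sim1/r(x_i)$. On $Y=\prod_iZ_i$, let $\ov M_1$ and $\ov M_2$ be the canonical nef bundles with height functions
\[
\sum_i|a_ibz_i|^2\qquad\text{and}\qquad\frac1m\Bigl|\gamma^{1/2}\sum_ia_ibz_i\Bigr|^2.
\]
As $\gamma\leq\theta^{-1}$, the bundle $\theta^{-1}\ov M_1-\ov M_2$ is nef. We set $\ov N=\ov M_1-\ov M_2$.

\emph{The bundle $N$ is big.} At a smooth point $z\in Y(\IC)$, we identify the tangent space with $\bigoplus_ibT_{z_i}$ by means of the maps $a_ib$. The curvature forms of $M_1$ and $N$ become
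\[
\sum_i|\xi_i|^2\qquad\text{and}\qquad\sum_i|\xi_i|^2-\frac1m\Bigl|\gamma^{1/2}\sum_i\xi_i\Bigr|^2.
\]
Up to eigenvalues equal to $1$, the second form has the same eigenvalues relative to the first as the operator
\[
J_z=1-\gamma^{1/2}\,\ov P_z\,\gamma^{1/2},\qquad\ov P_z=\frac1m\sum_iP_{z_i},
\]
on $T$. In particular, $c_1(\ov N)^D=\det(J_z)\,c_1(\ov M_1)^D$, and $|\det(J_z)|\leq\theta^{-g}$.

For the probability measure proportional to $c_1(\ov M_1)^D$, the projectors $P_{z_i}$ are independent and have means $S(Z_i,b)$. The expected squared Hilbert--Schmidt norm of $\ov P_z-\ov S$ is therefore at most $d/m$. By Chebyshev's inequality, $\|\ov P_z-\ov S\|\leq\theta^2/4$ outside a set of measure at most $16d/(m\theta^4)$. Where this bound holds,
\[
J_z\geq\theta\gamma-\theta/4\geq\theta/4.
\]
Demailly's holomorphic Morse inequality \cite{De85} bounds $\vol(N)$ from below by the integral of $c_1(\ov N)^D$ over the locus where the curvature has at most one negative eigenvalue. We apply it on a resolution of $Y$. With \eqref{eq:m}, we obtain
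\[
\vol(N)\geq\tfrac12(\theta/4)^g\,M_1^D.
\]

\emph{A small section.} We have
\[
\ov M_1^{\,D}\cdot\ov M_2\leq\theta^{-1}\,\ov M_1^{\,D+1}=\theta^{-1}(D+1)\,M_1^D\sum_ia_i^2\,\hh_\beta(Z_i)=o(M_1^D).
\]
By (D), some multiple $kN$ has a section $s\neq0$ on the normalization of $Y$ with $h(s)/k\leq o(1)$.

\emph{The contradiction.} We apply Lemma \ref{lem:faltings} to $s$ and $x=(x_1,\dots,x_m)$, with $w_i$ a sufficiently large bounded multiple of $a_i^2$ and with a small constant $\varepsilon$. This is legitimate, as $w_i/w_{i+1}\to\infty$. Alternative (ii) would give a subvariety $Z'\subsetneq Z_i$ through $x_i$ of bounded degree with $h(Z')=o(r(x_i)^2)$. This is excluded by the minimality of $D$. Hence (i) holds eventually. Put $y_i=b\xh_i$ and $\ov y=\frac1m\sum_iy_i$. If $\varepsilon$ is small enough, (i) gives
\[
\frac1m\sum_i|y_i|^2\geq\langle\gamma\ov y,\ov y\rangle-\frac1{20}.
\]
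For $u=bv$, we have $\langle\gamma\ov y,\ov y\rangle\geq2\langle\ov y,u\rangle-\langle\gamma^{-1}u,u\rangle$. Therefore,
\begin{align*}
\frac1m\sum_i|y_i-u|^2&\geq\langle(1-\ov S)u,u\rangle-\theta|u|^2-\frac1{20}\\
&=\frac1m\sum_iQ_{Z_i,b}(v)-\theta|bv|^2-\frac1{20}\ \geq\ \frac13-\frac1{20}-\frac1{20}.
\end{align*}
By Lemma \ref{lem:separate}, the left-hand side is at most $1/6$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Fix $\eta$ so small that Lemmas \ref{lem:count}, \ref{lem:onescale}, and \ref{lem:vojta} apply. By Lemma \ref{lem:count}, the relevant points of $X^\circ$ are covered by $O((6\sqrt{d+1})^\rho)$ cells. On a cell of non-large points, $r(x)^2$ lies between $h(X)$ and $(1+1/\eta)h(X)$. On a cell of large points, Lemma \ref{lem:vojta} confines $r(x)$ to at most $m$ intervals of the form $[r,2r/\eta]$. In both cases, the cell splits into boundedly many cells on which $r(x)$ varies by a factor of at most $1+\eta$. By Lemma \ref{lem:onescale}, each of these lies in a proper closed subset of degree at most $1/\eta$. Adding $X\setminus X^\circ$ completes the covering.
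\end{proof}

\end{document}
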